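\documentclass{llncs}

\usepackage{amsmath,amssymb,enumerate}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\newcommand{\OPT}{\textup{OPT}}
\spnewtheorem{numberedClaim}{Claim}{\itshape}{\rmfamily}
\spnewtheorem{fact}{Fact}{\bfseries}{\itshape}

\begin{document}

\title{A $(3/2+\delta)$-Hardness of Approximation for Graph Balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Graph balancing asks for an orientation of an edge-weighted graph that minimizes the largest weighted in-degree. It is the case of makespan minimization in restricted assignment in which no job has more than two eligible machines. Ebenlendr, Kr\v{c}\'{a}l and Sgall approximated it within 1.75 and ruled out every ratio below 1.5 unless P=NP. The ratio 1.5 was later attained for two edge weights, and it has remained open whether it can be attained in general.

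We show that it cannot. Specifically,

\begin{itemize}
\item \textbf{Hardness of approximation}: There is a constant $\delta>0$ for which it is NP-hard to distinguish instances of makespan at most $1$ from instances of makespan at least $3/2+\delta$. This holds for simple graphs of bounded degree with four edge weights. If the lightest jobs may be hyper edges, three weights suffice, so the 1.5-approximation of Huang and Ott for two weights does not extend to a third weight.

\item \textbf{Integrality gap}: The configuration-LP of graph balancing has integrality gap at least $3/2+10^{-6}$. The previous lower bound was $3/2$.
\end{itemize}

Both constructions use the overloaded nodes of one instance to force extra load onto a second instance.
\end{abstract}

\section{Introduction}

An instance of \textsc{graph balancing} is a multigraph with positive edge weights. An \emph{orientation} directs each edge to one of its endpoints, which \emph{receives} the edge. The \emph{load} of a node is the total weight it receives, and the goal is to minimize the \emph{makespan}, that is, the largest load. Reading nodes as machines and edges as jobs, one obtains a special case of \textsc{restricted assignment}, where a job may have any number of eligible machines. That problem is in turn a special case of scheduling on \textsc{unrelated machines} $(R||C_{\max})$.

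Lenstra, Shmoys, and Tardos~\cite{LST} proved that the two general problems can be approximated within 2, and within no ratio below 1.5 unless P=NP. Improving either bound is a well-known open problem~\cite{SW99,WS11}. Ebenlendr, Kr\v{c}\'{a}l and Sgall~\cite{EKS} singled out \textsc{graph balancing} as a simple case that still has the lower bound of 1.5 (see also~\cite{Asahiro}), and they gave a 1.75-approximation for it. With only two weights, the ratio 1.5 is achievable~\cite{CS16,HO,PS16}. The algorithm of Huang and Ott~\cite{HO} achieves it even with \emph{light hyper edges}, that is, when the lighter jobs may have any number of eligible machines. These results make 1.5 the natural candidate for the true approximability of \textsc{graph balancing}.

\subsubsection*{Our Result} We prove that the true value is larger.\\

\noindent\textbf{Hardness of approximation}: For some constant $\delta>0$, it is NP-hard to decide whether an instance of \textsc{graph balancing} has $\OPT\le 1$ or $\OPT\ge 3/2+\delta$ (Theorem~\ref{thm:main}). The instances are simple graphs of bounded degree with four fixed weights. With light hyper edges, three weights are enough (Theorem~\ref{thm:hyper}). In the model of~\cite{HO}, two is therefore exactly the largest number of weights that admits a 1.5-approximation, unless P=NP.\\[-5pt]

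\noindent\textbf{Integrality gap}: We give an explicit instance of \textsc{graph balancing} whose configuration-LP is feasible for makespan 1 and whose optimum is at least $3/2+10^{-6}$ (Theorem~\ref{thm:gap}). This bound needs no complexity assumption.\\

The hardness carries over to \textsc{restricted assignment} and \textsc{unrelated machines}. The constant $\delta$ in it comes from the PCP theorem and is very small, and we do not compute it. The exact approximability of \textsc{graph balancing} remains open, as does the case of three weights without hyper edges.

\subsubsection*{Our Technique}

The reductions of~\cite{Asahiro,EKS} represent a variable by an edge of weight 1 and pass its value on to the clauses through edges of weight $1/2$. If the formula is unsatisfiable, some node has to take half a unit too much. We call such a node \emph{jammed}. Once makespan $3/2$ is allowed, jamming costs nothing and the reduction says nothing more. Nor does it help to shrink the edges and fill the space gained with dedicated load, since this only lowers the load of a jammed node.

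We use two such constructions, joined by edges of tiny weight $\delta$, called \emph{sand}. The nodes of the first construction serve as \emph{guards}. If the formula is unsatisfiable, many guards are jammed. They have almost no room for sand, so the sand is forced onto the second construction. There a node that is jammed \emph{and} holds all its sand has load at least $3/2+\delta$.

The difficulty lies in the satisfiable case. The guards can then absorb only a small part of the sand, while a node that holds two edges of weight $1/2$ must be rid of all of it. We make this state rare. Every occurrence of a literal is repeated $k$ times, once for each of $k$ \emph{phases}, and each variable uses only the occurrences of one phase. Nodes of that phase give away all their sand. Every other node gives away just a $1/k$ fraction.

Already a single jammed guard is enough for the integrality gap, and we present this simpler argument first, in Section~\ref{sec:gap}. For NP-hardness we need groups of guards that always have room for some phase if the formula is satisfiable, and that are often completely jammed if it is not. We build them in Section~\ref{sec:hardness} from \textsc{label cover} and the long code~\cite{BGS}, with a whole copy of the first construction at each position of the code. The decoding follows the idea, used for hypergraph vertex cover in~\cite{DGKR}, that a dense family yields a short list of labels. Asking only that two out of several such lists agree goes back to Feige~\cite{Feige}.

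\subsubsection*{Related Work}

For arbitrary weights, Huang and Ott~\cite{HO} gave a combinatorial $(5/3+\beta/3)$-approximation when all jobs heavier than a $\beta$ fraction of the largest weight have two eligible machines, where $4/7\le\beta<1$. Jansen and Rohwedder~\cite{JR19} bounded the integrality gap of the configuration-LP of \textsc{graph balancing} by 1.749. An instance with gap 1.5 appears in~\cite{JLM}, and Shavit~\cite{Shavit} determined the smallest one with weights 1 and 2. The value 1.5 is also the best lower bound recorded in the recent study~\cite{EMV}.

For \textsc{restricted assignment}, Svensson~\cite{Svensson} showed that the gap is below 2, and Jansen and Rohwedder~\cite{JR17} reduced the bound to $11/6$. If an edge may have different weights at its two endpoints, the gap is 2~\cite{EKS,VW}.

\section{Preliminary}
\label{sec:pre}

We write $[k]=\{1,\dots,k\}$. The configuration-LP~\cite{BS} is feasible for makespan 1 exactly if the following is possible. Every node chooses a random set of incident edges, always of total weight at most 1, and for every edge the probabilities that its two endpoints choose it add up to at least 1.

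All our instances are built from one gadget, a variant of those in~\cite{Asahiro,EKS}. Let $\varphi$ be a CNF formula with at least three occurrences of literals in each clause, where a literal may be repeated. Let $1/2<W\le 1$.

\begin{definition} The \emph{formula graph} $G_W(\varphi)$ is built as follows.
\begin{enumerate}
\item For every literal $\ell$, take a rooted tree that has one leaf, called a \emph{terminal}, for each occurrence of $\ell$. The other nodes are \emph{forks}. The root is a fork with at most two children (none if $\ell$ does not occur), and every other fork has exactly two. An edge between a fork and a terminal has weight $1/2$.
\item Subdivide every edge between two forks by a node called a \emph{relay}. The edge above the relay has weight $1/2$ and the edge below it has weight $W$.
\item For every variable $x$, join the roots of $x$ and $\neg x$ by a \emph{central edge} of weight $W$.
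\item For every clause, join its terminals by a cycle and add one more edge between two of them, non-adjacent if possible. These \emph{clause edges} have weight $1/2$.
\end{enumerate}
\end{definition}

The \emph{upper edge} of a node is the edge to its parent, or the central edge if the node is a root. The edges to its children are its \emph{lower edges}. The \emph{nodes of $x$} are those in the trees of $x$ and $\neg x$. The tree of a literal with $n$ occurrences has at most $3n+1$ nodes. If every clause has at least four occurrences, the graph is simple.

\begin{definition} In an orientation of a formula graph, a node is
\begin{itemize}
\item \emph{jammed}, if it is a fork or relay that receives its upper edge and a lower edge, or a terminal that receives its upper edge and at least two clause edges;
\item \emph{slack}, if its load is at most $1/2$.
\end{itemize}
\end{definition}

Neither notion depends on the value of $W$, and both ignore any edges that we attach to the graph later. A jammed node of $G_W(\varphi)$ has load at least $W+1/2$. Every orientation \emph{induces} a truth assignment, in which a literal is false if its root receives the central edge.

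\begin{lemma}\label{lem:decode}
If the induced assignment falsifies a clause, then the tree of one of its literals contains a jammed node.
\end{lemma}

\begin{proof}
Suppose that no fork or relay in these trees is jammed. Their roots receive their upper edges. A fork or relay that receives its upper edge and is not jammed directs all its lower edges to its children. By induction, every terminal of the clause receives its upper edge. The clause has more clause edges than terminals, so some terminal also receives two clause edges and is jammed.
\qed\end{proof}

We next describe the orientations of makespan 1 that we will use. We do this locally, so that the description also serves for the configuration-LP.

\begin{itemize}
\item A \emph{setting of a variable} $x$ consists of a truth value and a set of \emph{selected} occurrences of the true literal. The central edge is directed to the root of the false literal. An edge of the two trees is directed upward if it lies between a selected terminal and the root, and downward otherwise.
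\item A \emph{setting of a clause} consists of a non-empty set of \emph{selected} occurrences in it, one of which is the \emph{witness}. The upper edge of a terminal is directed upward if the terminal is selected, and downward otherwise. One cycle edge is directed to the witness. The remaining clause edges form a connected graph with as many edges as nodes, and we orient them so that every terminal receives exactly one.
\end{itemize}

Settings of all variables and clauses that agree on the selected occurrences define an orientation of $G_W(\varphi)$. The next proposition is immediate from the definitions.

\begin{proposition}\label{pro:states} In any setting, the following holds.
\begin{enumerate}
\item A fork with a selected terminal below it receives exactly those lower edges that lead to selected terminals. Any other fork receives only its upper edge, or nothing if it is the root of a true literal.
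\item A relay receives exactly one edge. This is its upper edge unless a terminal below it is selected.
\item The witness receives two clause edges. Any other selected terminal receives one clause edge. An unselected terminal receives one clause edge and its upper edge.
\end{enumerate}
In particular, all loads in $G_W(\varphi)$ are at most $1$.
\end{proposition}

Finally, Section~\ref{sec:hardness} uses three known results. The first is Feige's form~\cite{Feige} of the PCP theorem~\cite{ALMSS,AS}.

\begin{fact}\label{fact:pcp}
There are a constant $\varepsilon>0$ and a polynomial-time map from 3CNF formulas $\Phi$ to formulas $\varphi$, with three distinct variables in each clause and five occurrences of each variable, such that the following holds. If $\Phi$ is satisfiable, so is $\varphi$. Otherwise every assignment falsifies at least an $\varepsilon$ fraction of the clauses of $\varphi$.
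\end{fact}

An instance of \textsc{label cover} consists of a bipartite graph $(A,B,E)$, label sets $\Sigma_A$ and $\Sigma_B$, and a map $\pi_e:\Sigma_A\to\Sigma_B$ for each edge. A labeling $\lambda$ of the nodes \emph{satisfies} the edge $e=(a,b)$ if $\pi_e(\lambda(a))=\lambda(b)$. Applying parallel repetition~\cite{Raz} to the clause-variable game of $\varphi$ gives the second result.

\begin{fact}\label{fact:lc}
For every $\eta>0$ there is a polynomial-time map from 3CNF formulas $\Phi$ to \textsc{label cover} instances with the following properties. All maps $\pi_e$ are surjective. The nodes of $A$ have degree $d_A$, those of $B$ have degree $d_B$, and $d_A,d_B,\Sigma_A,\Sigma_B$ depend only on $\eta$. If $\Phi$ is satisfiable, some labeling satisfies all edges. Otherwise no labeling satisfies more than an $\eta$ fraction of them.
\end{fact}

The third follows from explicit expanders and the expander mixing lemma; see~\cite[Chapters 21 and 22]{AB}.

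\begin{fact}\label{fact:exp}
For every $\gamma>0$ there is an integer $d$ with the following property. For every $n$ one can construct, in time polynomial in $n$, a $d$-regular bipartite multigraph with $n$ nodes on each side, in which any two sets of at least $\gamma n$ nodes on opposite sides are joined by at least $\gamma^2dn/2$ edges.
\end{fact}

\section{The Integrality Gap}
\label{sec:gap}

We begin with the second of the two constructions, which is common to both our results. Fix an integer $k\ge2$ and a number $\delta>0$ with $k^2\delta\le 1/4$, and put
$$ s=(k-1)\delta, \qquad W=1-ks. $$
Let $\varphi$ be a CNF formula with at least two literals in each clause.

\begin{definition}\label{def:reinforced} The \emph{reinforced graph} $R(\varphi)$ is built as follows.
\begin{enumerate}
\item Replace every occurrence of a literal by $k$ occurrences of it in the same clause, one for each \emph{phase} $t\in[k]$, and take the formula graph $G_W$ of the result. Choose the tree of each occurring literal so that, for every $t$, its terminals of phase $t$ are exactly the leaves of one rooted subtree.
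\item Give every fork and relay a phase. If it has terminals below it and they all have the same phase, it gets that phase. Otherwise it gets phase $1$.
\item Reduce the weight of the upper edge of every terminal to $1/2-s$.
\item Attach one \emph{row} to every terminal, and $k$ rows to every fork and relay. A row consists of $k$ \emph{sand edges} of weight $\delta$. Their other endpoints lie outside $R(\varphi)$ and will be specified later.
\end{enumerate}
\end{definition}

Without its sand, $R(\varphi)$ is a formula graph with modified weights. So Lemma~\ref{lem:decode} and the three items of Proposition~\ref{pro:states} apply to it. In a setting, we call a node \emph{needy} if it is a witness, or a fork that receives two lower edges.

\begin{lemma}\label{lem:reinforced} The following holds in $R(\varphi)$.
\begin{enumerate}
\item In any setting, a needy node has load at most $1$ if it receives no sand. Any other node has load at most $1$ if it receives at most $k-1$ edges from each of its rows.
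\item If a setting of $x$ selects only occurrences of phase $t$, then every needy fork of $x$ has phase $t$.
\item In any orientation, a jammed node that receives all its sand has load at least $3/2+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we use Proposition~\ref{pro:states}. Apart from sand, a needy node receives two edges of weight at most $1/2$. A fork or relay that is not needy receives at most one edge besides sand, so its load is at most $W+ks=1$. A terminal that is not needy has load at most $1/2+(1/2-s)+s=1$.

For (2), a needy fork is the lowest common ancestor of two terminals of phase $t$. It therefore lies in the subtree whose leaves are the terminals of phase $t$.

For (3), note that a row has weight $k\delta=s+\delta$. A jammed terminal with all its sand has load at least $(1/2-s)+1+(s+\delta)=3/2+\delta$. A jammed fork or relay with all its sand has load at least
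$$ (1-ks)+(1/2-s)+k(s+\delta)=3/2-s+k\delta=3/2+\delta. $$
\qed\end{proof}

In an orientation, we call a variable \emph{pressed} if each of its nodes receives all its sand. Lemma~\ref{lem:decode} and Lemma~\ref{lem:reinforced}(3) together give the property for which $R(\varphi)$ is designed.

\begin{proposition}\label{pro:pressed}
If all nodes of $R(\varphi)$ have load less than $3/2+\delta$, then the induced assignment satisfies every clause of $\varphi$ whose variables are all pressed.
\end{proposition}

We can now describe the gap instance. Let $\varphi_0$ be the unsatisfiable formula that consists of all eight clauses on three variables. Each literal occurs four times in it.

\begin{quote}
\textbf{Construction~1}: Let $k=20$ and $\delta=10^{-6}$. Take the formula graph $G_1(\varphi_0)$, using the complete binary tree on four terminals for every literal. For each of its nodes $u$, add a copy $R_u$ of $R(\varphi_0)$, and let all sand edges of $R_u$ end at $u$.
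\end{quote}

\begin{lemma}\label{lem:gapIntegral}
Every orientation of Construction~1 has makespan at least $3/2+\delta$.
\end{lemma}

\begin{proof}
Suppose that the makespan is smaller. By Lemma~\ref{lem:decode}, some node $u$ of $G_1(\varphi_0)$ is jammed. It has load at least $3/2$ without sand, so it receives no sand. All variables of $R_u$ are then pressed, and $\varphi_0$ is satisfiable by Proposition~\ref{pro:pressed}, a contradiction.
\qed\end{proof}

\begin{lemma}\label{lem:gapLP}
The configuration-LP of Construction~1 is feasible for makespan $1$.
\end{lemma}

\begin{proof}
We give every variable and every clause a random setting. Forks and relays choose their edges according to the setting of their variable, and terminals according to the setting of their clause. All edges other than sand are then covered with total probability 1, provided that each occurrence is selected with the same probability by its variable and by its clause.

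Consider $G_1(\varphi_0)$ first. A variable takes a uniformly random value. With probability $11/15$ it selects all four occurrences of the true literal, and otherwise it selects one of them uniformly. A clause chooses its witness uniformly, and with probability $1/5$ it also selects one of its other two occurrences, again uniformly. On both sides, an occurrence is selected with probability $2/5$.

Every node of $G_1(\varphi_0)$ is now slack with probability at least $1/15$. A relay is slack whenever its literal is false. A terminal is slack when it is selected but is not the witness, which has probability $2/5-1/3=1/15$. A fork has at least two terminals below it, and it is slack when one of them is the only selected one. This has probability at least $\frac12\cdot\frac4{15}\cdot\frac12=\frac1{15}$.

Whenever $u$ is slack, we let it choose all sand edges of $R_u$. Each of the six trees of $R_u$ has $4k$ terminals and fewer than $8k$ other nodes. So there are at most $6(4k^2+8k^3)=393600$ such edges, and their total weight is less than $1/2$.

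Now consider $R_u$. A variable chooses its value and a phase $t$ uniformly and independently. With probability $2/3$ it selects all occurrences of phase $t$ of the true literal, and otherwise it selects nothing. A clause selects only its witness, chosen uniformly from its $3k$ occurrences. On both sides, an occurrence is selected with probability $1/(3k)$. A terminal is needy with probability $1/(3k)$, and by Lemma~\ref{lem:reinforced}(2) a fork is needy with at most this probability.

A needy node chooses no sand. Any other node chooses all its sand except for one uniformly random edge of each row. By Lemma~\ref{lem:reinforced}(1), every chosen set has weight at most 1. A given sand edge is left out by its endpoint in $R_u$ with probability at most $\frac1{3k}+\frac1k=\frac1{15}$, and $u$ chooses it with at least this probability.
\qed\end{proof}

The two lemmas prove the result of this section.

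\begin{theorem}\label{thm:gap}
The integrality gap of the configuration-LP for \textsc{graph balancing} is at least $3/2+10^{-6}$.
\end{theorem}

\section{The Hardness Result}
\label{sec:hardness}

Two obstacles stand between Construction~1 and a reduction.

First, a guard $u$ was slack only with some probability, whereas a satisfiable formula must yield one actual orientation. We therefore replace the single guard by a \emph{squad}, which has guards for every pair of phases. For a satisfiable formula, each squad will have a phase $t^*$ such that all guards whose pair contains $t^*$ are slack. This frees the nodes of phase $t^*$ from all their sand, and it frees every other row from one edge.

Second, a guard can absorb only $1/(2\delta)$ sand edges. As $\delta$ must be a constant, a squad can look after only a constant-size piece of the formula. Moreover, only a small constant fraction of the squads will be jammed. So we hand out the pieces along an expander, in such a way that any such fraction of the squads sees almost all clauses.

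\subsection{Formal description of the reduction}

\begin{definition} A \emph{squad} of order $k$ in a formula graph is an array of $k^3$ distinct nodes $g(t,t',r)$, where $t,t',r\in[k]$. These nodes are its \emph{guards}. In an orientation, the squad is
\begin{itemize}
\item \emph{ready} at phase $t^*$, if $g(t,t',r)$ is slack whenever $t=t^*$ or $t'=t^*$;
\item \emph{jammed}, if all its guards are jammed.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:squads}
There are constants $k\ge2$, $\Delta$ and $\theta>0$ for which the following holds. Given a 3CNF formula $\Phi$, we can construct in polynomial time a simple formula graph $G$ and a non-empty list of squads of order $k$ in $G$, with every node in at most $\Delta$ squads, such that
\begin{enumerate}
\item if $\Phi$ is satisfiable, then $G$ has an orientation of makespan at most $1$ in which every squad is ready at some phase;
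\item if $\Phi$ is unsatisfiable, then in every orientation of $G$ at least a $\theta$ fraction of the squads is jammed.
\end{enumerate}
The weight $W\in(1/2,1]$ of $G$ can be chosen afterwards, without affecting the constants.
\end{lemma}

Given $\Phi$, let $G$ and its squads be as in Lemma~\ref{lem:squads}, and let $\varphi$ be as in Fact~\ref{fact:pcp}. Taking disjoint copies of either object preserves its properties. So we may assume that the number of squads and the number of clauses of $\varphi$ are the same number $N$. We apply Fact~\ref{fact:exp} with $\gamma=\min\{\theta,\varepsilon\}$ and obtain a bipartite multigraph $H$ between the squads and the clauses, regular of constant degree $D$. Let $J=k^5$.

We define a formula $\chi$. Every squad \emph{owns} $J$ \emph{pieces}. Each of them is a copy, on fresh variables, of the subformula of $\varphi$ formed by the clauses adjacent to the squad in $H$. The formula $\chi$ consists of all pieces, together with the clause $\neg x'\vee x''$ for every ordered pair $x',x''$ of distinct copies of the same variable of $\varphi$.

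A variable of $\varphi$ has at most $5DJ$ copies, so a variable of $\chi$ has at most $h=5+10DJ$ occurrences. In $R(\chi)$ it thus has at most $3kh+2$ nodes. A squad owns at most $3DJ$ variables. We set
$$ K=3DJ\Delta\,(3kh+2), \qquad \delta=\frac1{4K}. $$
Then $k^2\delta\le1/4$, and we let $s=(k-1)\delta$ and $W=1-ks$ as in Section~\ref{sec:gap}. None of the constants that determine $K$ depends on $\delta$ or $W$.

\begin{quote}
\textbf{Construction~2}: Take the disjoint union of $G$, with weight $W$, and $R(\chi)$. Let $z$ be a node of phase $t$ in $R(\chi)$, and let $g$ be the squad that owns its variable. The $k$ sand edges in the $r$-th row of $z$ end at the guards $g(t,1,r),\dots,g(t,k,r)$.
\end{quote}

The construction takes polynomial time and uses only the weights $W$, $1/2$, $1/2-s$ and $\delta$. The graph is simple, because every clause of $R(\chi)$ has at least $2k\ge4$ terminals and the guards of a squad are distinct. Every node of $G$ is incident with at most $K$ sand edges, and every node of $R(\chi)$ with at most $k^2$. Each node has at most four other edges, so all degrees are bounded.

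\begin{lemma}\label{lem:correct}
If $\Phi$ is satisfiable, then Construction~2 has $\OPT\le1$. Otherwise it has $\OPT\ge3/2+\delta$.
\end{lemma}

Sections~\ref{sec:proofSquads} and~\ref{sec:proofCorrect} contain the proofs of Lemmas~\ref{lem:squads} and~\ref{lem:correct}. Our main theorem follows.

\begin{theorem}\label{thm:main}
There is a constant $\delta>0$ such that it is NP-hard to distinguish instances of \textsc{graph balancing} with $\OPT\le1$ from those with $\OPT\ge3/2+\delta$. This holds for simple graphs of bounded degree with four fixed edge weights. In particular, \textsc{graph balancing} has no polynomial-time $1.5$-approximation unless P=NP.
\end{theorem}

If hyper edges are allowed, the reinforced graph is not needed and we save one weight.

\begin{theorem}\label{thm:hyper}
There is a constant $\delta'>0$ such that it is NP-hard to distinguish $\OPT\le1$ from $\OPT\ge3/2+\delta'$ when all job weights are in $\{1,1/2,\delta'\}$ and only jobs of weight $\delta'$ have more than two eligible machines.
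\end{theorem}

\begin{proof}
Take $G$ from Lemma~\ref{lem:squads} with $W=1$. For every squad, add a job of weight $\delta'=1/(4\Delta)$ that can be assigned to any of its guards. If $\Phi$ is satisfiable, assign each new job to a slack guard, whose load stays at most $1/2+\Delta\delta'\le1$. Otherwise some squad is jammed in every assignment, and its job is added to a load of at least $3/2$.
\qed\end{proof}

\subsection{Proof of Lemma~\ref{lem:squads}}
\label{sec:proofSquads}

The proof has two steps. We first build a hard formula graph in which any node can be made slack. We then combine many copies of it by means of \textsc{label cover}.

\begin{numberedClaim}\label{cla:flexible}
There are constants $L$ and $p\in(0,1]$ for which the following holds. Given $\Phi$, we can construct in polynomial time a simple formula graph $F$ and a \emph{class} $c(u)\in[L]$ for each of its nodes $u$, such that for every $W\in(1/2,1]$,
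\begin{enumerate}
\item if $\Phi$ is satisfiable, then for each $c\in[L]$ there is an orientation $O_c$ of $F$ of makespan at most $1$ in which all nodes of class $c$ are slack;
\item if $\Phi$ is unsatisfiable, then in every orientation of $F$ at least a $p$ fraction of the nodes is jammed.
\end{enumerate}
\end{numberedClaim}

\begin{proof}
Let $\varphi$ be as in Fact~\ref{fact:pcp}, with $m$ clauses. Take two copies of $\varphi$ on disjoint variables, and call them the two \emph{sides}. Join their clauses by the $d$-regular multigraph of Fact~\ref{fact:exp} with $\gamma=\varepsilon$. For each edge of this multigraph, form the disjunction of the two clauses that it joins. This gives a formula $\psi$ with $dm$ clauses of six literals each, in which every variable occurs $5d$ times. Let $F=G_W(\psi)$. It is simple and has at most $18dm+12m\le30dm$ nodes.

Suppose that $\Phi$ is unsatisfiable. Any assignment falsifies at least $\varepsilon m$ clauses on each side, and hence at least $\varepsilon^2dm/2$ clauses of $\psi$. By Lemma~\ref{lem:decode}, each clause falsified by the induced assignment contains a variable that has a jammed node. A variable accounts for at most $5d$ clauses, so at least $\varepsilon^2m/10$ nodes are jammed. This proves (2) with $p=\varepsilon^2/(300d)$.

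The classes are the $L=20d$ triples $(\sigma,b,i)$ of a side $\sigma$, a truth value $b$, and an index $i\in[5d]$. Number the occurrences of each literal. Let $u$ be a node in the tree of a literal $\ell$ of side $\sigma$. Its class $(\sigma,b,i)$ is chosen as follows.
\begin{itemize}
\item If $u$ is a relay, then $b$ is the value of the variable that makes $\ell$ false, and $i=1$.
\item Otherwise $b$ is the value that makes $\ell$ true, and $i$ is the number of a terminal at or below $u$. If $\ell$ does not occur, then $i=1$.
\end{itemize}

Suppose that $\Phi$ is satisfiable. To define $O_{(\sigma,b,i)}$, give the side other than $\sigma$ a satisfying assignment. In every clause of $\psi$, select a true occurrence from that side as the witness. Set all variables of side $\sigma$ to $b$, and select in addition the $i$-th occurrence, if it exists, of every true literal of side $\sigma$. Each tree of side $\sigma$ then has at most one selected terminal, and that terminal is not a witness. By Proposition~\ref{pro:states}, the makespan is at most 1 and every node of class $(\sigma,b,i)$ is slack.
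\qed\end{proof}

We now set
$$ M=2L^2\ln(4/p), \qquad \eta=\frac{(p/4)^3}{6M^2}, $$
and apply Fact~\ref{fact:lc} to $\Phi$ with this $\eta$. Let $k=\max\{2,|\Sigma_A|^3\}$ and $Q=\lceil2k^3/p\rceil$.

The graph $G$ consists of disjoint copies of $F$, one for every triple $(a,f,q)$ with $a\in A$, $f:\Sigma_A\to[L]$ and $q\in[Q]$. It is the formula graph of a conjunction of disjoint copies of $\psi$. We write $(a,f,q,u)$ for the node $u$ in the copy $(a,f,q)$.

A \emph{window} is a tuple $(u,e_1,e_2,e_3)$, where $u$ is a node of $F$ and $e_i=(a_i,b)$ are edges of the \textsc{label cover} instance, not necessarily distinct, with a common endpoint $b\in B$. A triple $(\lambda_1,\lambda_2,\lambda_3)\in\Sigma_A^3$ is \emph{consistent} for the window if
$$\pi_{e_1}(\lambda_1)=\pi_{e_2}(\lambda_2)=\pi_{e_3}(\lambda_3).$$
There are at most $k$ consistent triples, and by surjectivity there is at least one. For each window, list all of them as $(\lambda^t_1,\lambda^t_2,\lambda^t_3)$, $t\in[k]$, with repetitions if necessary. A node of $G$ \emph{fits} the pair of phases $(t,t')$ if, for some $i\in[3]$, it has the form $(a_i,f,q,u)$ with
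$$ f(\lambda_i^t)=f(\lambda_i^{t'})=c(u). $$
The \emph{squads of the window} are all arrays $g$ of $k^3$ distinct nodes in which every $g(t,t',r)$ fits $(t,t')$. Our list is the concatenation of the squads of all windows.

A window has at least one squad, since $Q\ge k^3$ and $f$ may be constant. It has at most $N_0=(3QL^{|\Sigma_A|})^{k^3}$ squads. A node $(a,f,q,u)$ can appear only in the squads of the at most $3d_Ad_B^2$ windows that involve both $u$ and $a$. So we can take $\Delta=3d_Ad_B^2N_0$. All these numbers are constants, and the construction takes polynomial time. It remains to verify the two items of the lemma.

\subsubsection{Case 1: $\Phi$ is satisfiable.}

Let $\lambda$ be a labeling that satisfies all edges. Orient the copy $(a,f,q)$ according to $O_{f(\lambda(a))}$. The makespan is at most 1. For any window, the triple $(\lambda(a_1),\lambda(a_2),\lambda(a_3))$ is consistent, so it is listed at some position $t^*$. A node $(a_i,f,q,u)$ that fits a pair containing $t^*$ satisfies $f(\lambda(a_i))=c(u)$. Its copy is oriented according to $O_{c(u)}$, so the node is slack. Hence every squad of the window is ready at phase $t^*$.

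\subsubsection{Case 2: $\Phi$ is unsatisfiable.}

Fix an orientation of $G$. For a node $u$ of $F$ and $a\in A$, let
$$ S(u,a)=\{f : (a,f,q,u)\mbox{ is jammed for at least $k^3$ values of $q$}\}. $$
Call the pair $(u,a)$ \emph{dense} if $S(u,a)$ contains at least a $p/4$ fraction of all functions $\Sigma_A\to[L]$.

\begin{numberedClaim}\label{cla:dense}
At least a $p/4$ fraction of the pairs $(u,a)$ is dense.
\end{numberedClaim}

\begin{proof}
By Claim~\ref{cla:flexible}(2), at least a $p$ fraction of the nodes of $G$ is jammed. The jammed nodes $(a,f,q,u)$ with $f\notin S(u,a)$ make up at most a $k^3/Q\le p/2$ fraction of all nodes. The nodes with $f\in S(u,a)$ for which $(u,a)$ is not dense make up at most a $p/4$ fraction. So at least a $p/4$ fraction of all nodes belongs to dense pairs.
\qed\end{proof}

\begin{numberedClaim}\label{cla:list}
For every dense pair $(u,a)$ there is a set $\Lambda(u,a)$ of at most $M$ labels with the following property. For all $\lambda,\lambda'\in\Sigma_A\setminus\Lambda(u,a)$, some $f\in S(u,a)$ satisfies $f(\lambda)=f(\lambda')=c(u)$.
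\end{numberedClaim}

\begin{proof}
Call a set of one or two labels \emph{bad} if no $f\in S(u,a)$ equals $c(u)$ on the whole set. Take a maximal family of pairwise disjoint bad sets, say $j$ of them, and let $\Lambda(u,a)$ be its union. By maximality, every bad set meets $\Lambda(u,a)$, which is the required property.

A uniformly random function equals $c(u)$ on a given set of the family with probability at least $L^{-2}$, and these $j$ events are independent. None of them holds for a function in $S(u,a)$. Therefore $p/4\le(1-L^{-2})^j\le e^{-j/L^2}$, and $|\Lambda(u,a)|\le2j\le M$.
\qed\end{proof}

Let $\Lambda(u,a)=\emptyset$ if $(u,a)$ is not dense. Call a window \emph{good} if all three pairs $(u,a_i)$ are dense and the three sets $\pi_{e_i}(\Lambda(u,a_i))$, $i\in[3]$, are pairwise disjoint.

\begin{numberedClaim}\label{cla:good}
At least a $(p/4)^3/2$ fraction of the windows is good.
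\end{numberedClaim}

\begin{proof}
A uniformly random window is obtained by choosing $u$ and $b$ uniformly, and then three edges at $b$ uniformly and independently. By regularity, each $e_i$ is uniform in $E$ and each $a_i$ is uniform in $A$. Given $u$ and $b$, the three events ``$(u,a_i)$ is dense'' are independent and have the same probability. By Claim~\ref{cla:dense} and the convexity of $y\mapsto y^3$, all three hold with probability at least $(p/4)^3$.

Now fix $u$, and let $\rho$ be the probability that $\pi_{e_1}(\Lambda(u,a_1))$ and $\pi_{e_2}(\Lambda(u,a_2))$ intersect. Consider the following random labeling, in which all choices are uniform and independent, and an arbitrary label is used if a list is empty. Every $a\in A$ takes a label from $\Lambda(u,a)$. Every $b\in B$ chooses an incident edge $e_2=(a_2,b)$ and a label $\lambda\in\Lambda(u,a_2)$, and takes $\pi_{e_2}(\lambda)$. In expectation this satisfies at least a $\rho/M^2$ fraction of the edges, so $\rho\le M^2\eta$.

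The same bound holds for the other two pairs of indices. A window is thus good with probability at least $(p/4)^3-3M^2\eta=(p/4)^3/2$.
\qed\end{proof}

\begin{numberedClaim}\label{cla:jammedSquad}
Every good window has a jammed squad.
\end{numberedClaim}

\begin{proof}
The three labels of a consistent triple have the same projection. So for each phase $t$, at most one index $i$ satisfies $\lambda_i^t\in\Lambda(u,a_i)$. Two phases $t$ and $t'$ thus exclude at most two of the three indices, and for some $i$ neither $\lambda_i^t$ nor $\lambda_i^{t'}$ lies in $\Lambda(u,a_i)$. By Claim~\ref{cla:list}, some $f\in S(u,a_i)$ equals $c(u)$ on both labels. By the definition of $S(u,a_i)$, at least $k^3$ jammed nodes fit $(t,t')$. We can therefore fill the $k^3$ positions of a squad one by one with distinct jammed nodes.
\qed\end{proof}

Since a window has at most $N_0$ squads, Claims~\ref{cla:good} and~\ref{cla:jammedSquad} give the second item with $\theta=(p/4)^3/(2N_0)$. This proves Lemma~\ref{lem:squads}.

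\subsection{Proof of Lemma~\ref{lem:correct}}
\label{sec:proofCorrect}

\subsubsection{Case 1: $\Phi$ is satisfiable.}

Orient $G$ as in Lemma~\ref{lem:squads}(1). Direct a sand edge to its guard if the guard is slack, and to its endpoint in $R(\chi)$ otherwise. A slack node of $G$ ends up with load at most $1/2+K\delta<1$, and the other nodes of $G$ receive no sand.

For a variable $x$ of $\chi$, let $t_x$ be a phase at which the squad $g$ that owns $x$ is ready. Consider a node $z$ of $x$, of phase $t$. Its $r$-th row contains an edge to the slack guard $g(t,t_x,r)$, so $z$ receives at most $k-1$ edges from each row. If $t=t_x$, then all guards adjacent to $z$ are slack, and $z$ receives no sand at all.

A satisfying assignment of $\varphi$ gives one of $\chi$. In each clause of $\chi$, choose a true literal, say of the variable $x$, and select its occurrence of phase $t_x$ as the witness. Select nothing else. These settings orient the remaining edges of $R(\chi)$. By the choice of the witnesses and Lemma~\ref{lem:reinforced}(2), every needy node of $x$ has phase $t_x$. By Lemma~\ref{lem:reinforced}(1), all loads in $R(\chi)$ are at most 1.

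\subsubsection{Case 2: $\Phi$ is unsatisfiable.}

Suppose that some orientation has makespan less than $3/2+\delta$. By Lemma~\ref{lem:squads}(2), at least $\theta N$ squads are jammed in its restriction to $G$.

A jammed guard has load at least $W+1/2=3/2-ks$ without sand. With $k^2$ sand edges its load would be at least $3/2+k\delta$, so it receives fewer than $k^2$ of them. The $k^3$ guards of a jammed squad together receive fewer than $k^5=J$ sand edges. The $J$ pieces owned by the squad have disjoint sets of sand edges, and all these edges end at its guards. Hence in at least one piece all variables are pressed. Choose one such piece for every jammed squad.

By Proposition~\ref{pro:pressed}, the induced assignment satisfies the chosen pieces, as well as all clauses $\neg x'\vee x''$ between their variables. So all copies of a variable of $\varphi$ that lie in chosen pieces have the same value. Give the variable this value, and set the variables without such a copy arbitrarily. The resulting assignment satisfies every clause of $\varphi$ that is adjacent in $H$ to a jammed squad.

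On the other hand, by Fact~\ref{fact:pcp} this assignment falsifies at least $\varepsilon N$ clauses. By Fact~\ref{fact:exp}, one of them is adjacent to a jammed squad. This contradiction proves Lemma~\ref{lem:correct}, and with it Theorem~\ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{AB} Arora, S., Barak, B.: Computational Complexity: A Modern Approach. Cambridge University Press (2009)

\bibitem{ALMSS} Arora, S., Lund, C., Motwani, R., Sudan, M., Szegedy, M.: Proof verification and the hardness of approximation problems. J. ACM 45(3), 501--555 (1998)

\bibitem{AS} Arora, S., Safra, S.: Probabilistic checking of proofs: a new characterization of NP. J. ACM 45(1), 70--122 (1998)

\bibitem{Asahiro} Asahiro, Y., Jansson, J., Miyano, E., Ono, H., Zenmyo, K.: Approximation algorithms for the graph orientation minimizing the maximum weighted outdegree. J. Comb. Optim. 22, 78--96 (2011)

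\bibitem{BS} Bansal, N., Sviridenko, M.: The Santa Claus problem. In: STOC (2006)

\bibitem{BGS} Bellare, M., Goldreich, O., Sudan, M.: Free bits, PCPs, and nonapproximability---towards tight results. SIAM J. Comput. 27(3), 804--915 (1998)

\bibitem{CS16} Chakrabarty, D., Shiragur, K.: Graph balancing with two edge types. arXiv:1604.06918 (2016)

\bibitem{DGKR} Dinur, I., Guruswami, V., Khot, S., Regev, O.: A new multilayered PCP and the hardness of hypergraph vertex cover. SIAM J. Comput. 34(5), 1129--1146 (2005)

\bibitem{EKS} Ebenlendr, T., Kr\v{c}\'{a}l, M., Sgall, J.: Graph balancing: a special case of scheduling unrelated parallel machines. Algorithmica 68(1), 62--80 (2014). Preliminary version in SODA 2008

\bibitem{EMV} Encz, K.I., Mastrolilli, M., Vercesi, E.: Integrality gap preserving reductions. arXiv:2609.19967 (2026)

\bibitem{Feige} Feige, U.: A threshold of $\ln n$ for approximating set cover. J. ACM 45(4), 634--652 (1998)

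\bibitem{HO} Huang, C.-C., Ott, S.: A combinatorial approximation algorithm for graph balancing with light hyper edges. In: ESA (2016). arXiv:1507.07396

\bibitem{JLM} Jansen, K., Land, K., Maack, M.: Estimating the makespan of the two-valued restricted assignment problem. In: SWAT (2016)

\bibitem{JR17} Jansen, K., Rohwedder, L.: On the configuration-LP of the restricted assignment problem. In: SODA (2017). arXiv:1611.01934

\bibitem{JR19} Jansen, K., Rohwedder, L.: Local search breaks 1.75 for graph balancing. In: ICALP (2019). arXiv:1811.00955

\bibitem{LST} Lenstra, J.K., Shmoys, D.B., Tardos, \'{E}.: Approximation algorithms for scheduling unrelated parallel machines. Math. Program. 46, 259--271 (1990)

\bibitem{PS16} Page, D.R., Solis-Oba, R.: A 3/2-approximation algorithm for the graph balancing problem with two weights. Algorithms 9(2), 38 (2016)

\bibitem{Raz} Raz, R.: A parallel repetition theorem. SIAM J. Comput. 27(3), 763--803 (1998)

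\bibitem{SW99} Schuurman, P., Woeginger, G.J.: Polynomial time approximation algorithms for machine scheduling: ten open problems. J. Scheduling 2(5), 203--213 (1999)

\bibitem{Shavit} Shavit, A.Y.: A minimum witness for the 3/2 configuration-linear-program gap in two-weight graph balancing, unique at its size. arXiv:2608.13318 (2026)

\bibitem{Svensson} Svensson, O.: Santa Claus schedules jobs on unrelated machines. SIAM J. Comput. 41(5), 1318--1341 (2012)

\bibitem{VW} Verschae, J., Wiese, A.: On the configuration-LP for scheduling on unrelated machines. J. Scheduling 17(4), 371--383 (2014)

\bibitem{WS11} Williamson, D.P., Shmoys, D.B.: The Design of Approximation Algorithms. Cambridge University Press (2011)

\end{thebibliography}

\end{document}
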